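\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\uind}{u_{\mathrm{ind}}}
\newcommand{\se}{\subseteq}
\newcommand{\sm}{\setminus}
\setlist{itemsep=2pt,parsep=1pt,topsep=3pt}

\title{A separator threshold for sparse universal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is universal for a family if it contains each member of the family as a subgraph. Separators have been used to build sparse universal graphs since the work of Babai, Chung, Erd\H{o}s, Graham and Spencer in 1982. We determine how small the separators have to be. For the $n$-vertex graphs whose $k$-vertex subgraphs all have balanced separators of size $s(k)$, the least number of edges of a universal graph is $n^{1+o(1)}$ if $s(k)=o(k/\log k)$, and $n^{2-o(1)}$ if $s(k)=\omega(k/\log k)$. The same method gives adjacency labels of $(1+o(1))\log_2 n$ bits for every class of subexponential expansion, and no exponential bound on the expansion suffices for this.
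\end{abstract}

\section{Introduction}

A graph $\Gamma$ is \emph{universal} for a family $\cH$ if every member of $\cH$ is a subgraph of $\Gamma$, and \emph{induced-universal} if every member is an induced subgraph. We write $u(\cH)$ for the least number of edges of a universal graph, and $\uind(\cH)$ for the least number of vertices of an induced-universal graph. An induced-universal graph on $2^b$ vertices gives an adjacency labelling scheme with labels of $b$ bits. All logarithms are to base~$2$.

Sparseness of the graphs in $\cH$ does not bring $u(\cH)$ close to linear. For the $n$-vertex graphs of maximum degree $\Delta$ it has order $n^{2-2/\Delta}$ \cite{ACKRRS,AC}. Allen, B\"ottcher and Liebenau~\cite{ABL} showed that for $D$-degenerate graphs it is $n^{2-1/D}$ up to a polylogarithmic factor. Trees, in contrast, need only $\Theta(n\log n)$ edges~\cite{CG}, and the classical way to obtain such savings is through separators. Babai, Chung, Erd\H{o}s, Graham and Spencer~\cite{BCEGS} obtained $O(n^{3/2})$ edges for planar graphs by an argument that uses nothing but separators of size $O(\sqrt n)$; see also Chung~\cite{Chung}. For planar graphs of bounded degree this was improved to $O(n\log n)$ by Bhatt, Chung, Leighton and Rosenberg~\cite{BCLR}, and to $O(n)$ by Capalbo~\cite{Cap}.

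Near-linear bounds for all planar graphs came much later, from product structure theory. Dujmovi\'c, Esperet, Gavoille, Joret, Micek and Morin~\cite{DEGJMM} proved $\uind=n^{1+o(1)}$, which Rotbart~\cite{Rot} recently sharpened to $n(\log n)^{O(1)}$, and Esperet, Joret and Morin~\cite{EJM} proved $u=n^{1+o(1)}$. Using the graph minor structure theorem, Dujmovi\'c, Gavoille, Joret, Micek, Morin and Wood~\cite{DGJMMW1,DGJMMW2} extended the $n^{1+o(1)}$ bounds to every proper minor-closed class. In~\cite{DGJMMW1} they raise the problem of determining which hereditary classes have labels of $(1+o(1))\log n$ bits. Having few members is not enough, as Bonnet, Duron, Sylvester, Zamaraev and Zhukovskii~\cite{BDSZZ} showed.

We study this problem, and its counterpart for $u$, for classes defined by the size of their separators. A \emph{balanced separator} of a $k$-vertex graph is a set of vertices whose removal leaves components with at most $2k/3$ vertices. Given $s\colon\mathbb N\to[1,\infty)$, let $\cH(n,s)$ be the family of $n$-vertex graphs in which, for every $k$, every $k$-vertex subgraph has a balanced separator of size at most $s(k)$. Let $\cH_\Delta(n,s)$ consist of its members of maximum degree at most $\Delta$, and $\cH(n,s,D)$ of its $D$-degenerate members.

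\begin{question}\label{q:main}
For which functions $s$ is $u(\cH(n,s))=n^{1+o(1)}$?
\end{question}

We show that the exponent jumps from $1$ to $2$ as $s(k)$ passes the order $k/\log k$. We begin with the lower bound.

\begin{theorem}\label{thm:lower}
Let $s\colon\mathbb N\to[1,\infty)$.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{lower:a} If $s(k)=\Omega(k/\log k)$, then there is $c>0$ such that $u(\cH_3(n,s))$ and $\uind(\cH_3(n,s))$ are at least $n^{1+c}$ for all large $n$.
\item\label{lower:b} If $s(k)=\omega(k/\log k)$, then $u(\cH(n,s))=n^{2-o(1)}$. More precisely, for all fixed $\Delta\ge3$ and $D\ge2$,
\[u(\cH_\Delta(n,s))\ge n^{2-2/\Delta-o(1)},\qquad u(\cH(n,s,D))\ge n^{2-1/D-o(1)},\]
and $\uind(\cH(n,s,D))\ge n^{D-o(1)}$.
\end{enumerate}
\end{theorem}

The exponents $2-2/\Delta$ and $2-1/D$ are those of~\cite{AC} and~\cite{ABL}, where no separators are assumed. So above the threshold, separators do not improve the exponent at all. Our main theorem states that below the threshold they give the best exponent possible, with no restriction on degrees and no spare vertices.

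\begin{theorem}\label{thm:main}
If $s(k)=o(k/\log k)$, then $\cH(n,s)$ has a universal graph with exactly $n$ vertices and $n^{1+o(1)}$ edges. Moreover, for each fixed $D$, the family $\cH(n,s,D)$ has an induced-universal graph with $n^{1+o(1)}$ vertices and edges.
\end{theorem}

This answers Question~\ref{q:main} whenever $s(k)\log k/k$ has a limit in $[0,\infty]$: the limit has to be zero.

We deduce Theorem~\ref{thm:main} from a more general statement. A \emph{depth-$r$ minor} of $H$ is a graph obtained from a subgraph of $H$ by contracting disjoint connected subgraphs of radius at most~$r$.

\begin{theorem}\label{thm:shallow}
For all $\eps>0$ and $D\ge1$ there are $C,\delta>0$ such that the following holds for large $n$. Let $\cH$ be the family of $n$-vertex graphs that do not have $K_{\lceil n^\delta\rceil}$ as a depth-$(C\log n)$ minor. Then $\cH$ has a universal graph with $n$ vertices and at most $n^{1+\eps}$ edges. The $D$-degenerate members of $\cH$ have an induced-universal graph with at most $n^{1+\eps}$ vertices and at most $n^{1+\eps}$ edges.
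\end{theorem}

A class has \emph{expansion} $f$ if, for every $r\ge0$, all depth-$r$ minors of its members have average degree at most $f(r)$; see~\cite{NO}. Such a class has bounded degeneracy. Hence Theorem~\ref{thm:shallow} shows that every class of expansion $2^{o(r)}$ has universal graphs with $n^{1+o(1)}$ edges and labels of $(1+o(1))\log n$ bits. This is also sharp: for any $c>0$, the graphs used for Theorem~\ref{thm:lower}\ref{lower:a} can be chosen to have expansion $O(2^{cr})$.

One of our lemmas also closes a gap in a related counting problem. A class is \emph{small} if it has at most $n!\,2^{O(n)}$ labelled $n$-vertex members. Dvo\v{r}\'ak and Norine~\cite{DN} proved that classes of expansion $2^{O(r^\beta)}$ are small if $\beta<1/3$, and need not be small if $\beta>1/2$. The critical exponent is $1/2$.

\begin{theorem}\label{thm:small}
If $\beta<1/2$, then every class of expansion $2^{O(r^\beta)}$ has at most $2^{O(n)}$ members on $n$ vertices up to isomorphism. In particular, it is small.
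\end{theorem}

\section{Proofs}

We start with Theorem~\ref{thm:lower}. An \emph{$N$-lift} of a graph $B$ is obtained by replacing each vertex by $N$ vertices, and each edge by a perfect matching between the corresponding sets. As in~\cite{ADJMNS}, we apply the counting argument of~\cite{ACKRRS} to lifts. The task is to find a base graph $B$, much smaller than $n$, all of whose lifts have small separators. These separators will come from coordinate cuts in a hypercube, which Moshkovitz and Shapira~\cite{MS} used in a similar way.

Call a graph \emph{$g$-wide} if there is a map $\pi$ from its vertices to some hypercube $\{0,1\}^d$ such that adjacent vertices have images at Hamming distance one, and every cycle contains two vertices whose images are at distance more than $4g$.

\begin{lemma}\label{lem:wide}
Let $g,\Delta\ge1$ be integers, and let $H$ be a $g$-wide graph of maximum degree at most $\Delta$. Then every $k$-vertex subgraph of $H$ has a balanced separator of size at most $\max\{1,(\Delta+2)k/g\}$.
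\end{lemma}

\begin{proof}
Subgraphs of $H$ are $g$-wide, so we may assume that $H$ has $k$ vertices. If $k<g$, then $H$ is a forest and one vertex suffices. Suppose that $k\ge g$.

Start with $R=V(H)$. For each coordinate $i$, let $z_i$ be a most common value of $\pi_i$ on $R$, and let $A_i=\{v\in R:\pi_i(v)\ne z_i\}$, so that $|A_i|\le k/2$. If $e(A_i,R\sm A_i)<\Delta|A_i|/g$ for some $i$, mark the edges between $A_i$ and $R\sm A_i$, remove $A_i$ from $R$, and repeat with the new set $R$. In total we mark at most $\Delta k/g$ edges. Each edge crosses only one coordinate cut, so at the end
\[\sum_{v\in R}\operatorname{dist}(\pi(v),z)=\sum_i|A_i|\le\frac g\Delta\,e(H[R])\le\frac{g|R|}2\,.\]
Thus at most $k/2$ vertices of $R$ have images at distance more than $g$ from $z$.

Choose $a\in\{g+1,\dots,2g\}$ such that at most $k/g$ vertices of $R$ have images at distance exactly $a$ from $z$. Delete these vertices, and one end of every marked edge. The vertices of $R$ at distance less than $a$ induce a forest, because $H$ is $g$-wide. Deleting one more vertex splits this forest into components with at most $k/2$ vertices. Every other component lies in a removed set $A_i$, or among the vertices of $R$ at distance more than $a$, and so also has at most $k/2$ vertices. We have deleted at most $(\Delta+1)k/g+1\le(\Delta+2)k/g$ vertices.
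\end{proof}

The next lemma supplies the base graph. Related covers, and edge labellings found with the local lemma, appear in the work of Arzhantseva, Guentner and \v{S}pakula~\cite{AGS} and Osajda~\cite{Osa}. For us it is essential that the size is only exponential in $g$.

\begin{lemma}\label{lem:base}
For every graph $F$ with at least three edges there is $A>0$ such that, for every integer $g\ge1$, some lift of $F$ with at most $2^{Ag}$ vertices is $g$-wide.
\end{lemma}

\begin{proof}
Let $\ell=8g$ and $\Delta=\Delta(F)$. Implicit constants depend only on $F$. By a theorem of Erd\H{o}s and Sachs~\cite{ES}, there is an $e(F)$-regular graph $Y$ of girth more than $\ell$ with $2^{O(\ell)}$ vertices. Passing to a double cover, we may assume that $Y$ is bipartite, so it has a proper edge colouring with colour set $E(F)$. Define $B_0$ on $V(F)\times V(Y)$ by joining $(x,y)$ to $(x',y')$ if $xx'\in E(F)$ and $yy'$ is an edge of colour $xx'$. This is a lift of $F$. Its cycles project to closed non-backtracking walks in $Y$, so its girth exceeds $\ell$.

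Give the edges of $B_0$ independent uniform labels from $[d]$, where $d=(16\Delta)^4\ell$. A path with $\ell$ edges receives at most $3\ell/4$ distinct labels with probability at most $2^\ell(\ell/d)^{\ell/4}=(8\Delta)^{-\ell}$. It shares an edge with at most $\ell^2\Delta^\ell$ such paths, including itself. Since $e\ell^28^{-\ell}<1$, the Lov\'asz local lemma gives a labelling in which every such path has more than $3\ell/4$ distinct labels. Then more than $\ell/2=4g$ labels occur on it exactly once.

Define $B$ on $V(B_0)\times\{0,1\}^d$ by joining $(b,z)$ to $(b',z')$ if $bb'$ is an edge of $B_0$, and its label is the only coordinate in which $z$ and $z'$ differ. Then $B$ is a lift of $B_0$, hence of $F$, and has $2^{O(\ell)}$ vertices. Every cycle of $B$ has more than $\ell$ edges, and any $\ell$ consecutive edges project to a path in $B_0$. The second entries of the two ends of such a segment differ in more than $4g$ coordinates. So $B$ is $g$-wide.
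\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Every lift of a $g$-wide graph is $g$-wide, since the projection of a cycle contains a cycle. Replacing every edge of a $g$-wide graph by a path with $m$ edges gives an $mg$-wide graph: repeat each coordinate $m$ times, and change the copies one at a time along the path. Adding isolated vertices does not affect wideness.

Fix a connected graph $F$ with $\rho=e(F)/v(F)>1$, a number $0<\delta<1/2$, and an integer $m\ge1$. We only use $m>1$ when $F=K_4$. Let $n$ be large, let $A$ be given by Lemma~\ref{lem:base}, and let $g=\lfloor\delta\log n/A\rfloor$. Take a $g$-wide lift $B$ of $F$ with $b\le n^\delta$ vertices. Put $N=\lfloor n/(m\rho b)\rfloor$ and $v=bN=\Theta(n)$. There are $(N!)^{\rho b}$ lifts of $B$ on the vertex set $V(B)\times[N]$, so the number of their isomorphism classes is at least
\[(N/e)^{\rho v}/v!\ge n^{\theta v},\qquad\text{where }\theta=(1-2\delta)\rho-1\,.\]
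Replace every edge of each lift by a path with $m$ edges. Non-isomorphic lifts remain non-isomorphic, since a cubic graph can be recovered from its subdivision. The resulting graphs have $m\rho v\le n$ edges, $v'=v+(m-1)\rho v\le m\rho v$ vertices, and no isolated vertices.

Suppose that
\begin{equation}\label{eq:liminf}
\liminf_{k\to\infty}\frac{s(k)\log k}{k}>\frac{2A(\Delta(F)+2)}{m\delta}\,.
\end{equation}
Then these graphs, padded with isolated vertices, belong to $\cH(n,s)$. Indeed, the bound of Lemma~\ref{lem:wide} equals $1$ unless $k=\Omega(\log n)$. For such $k$ it is at most $s(k)$, by~\eqref{eq:liminf} and because $g\ge\delta\log k/(2A)$.

A graph with $E$ edges that contains all these graphs satisfies $\binom{E}{m\rho v}\ge n^{\theta v}$. A graph with $U$ vertices that contains them all as induced subgraphs satisfies $\binom U{v'}\ge n^{\theta v}$. Hence
\begin{equation}\label{eq:count}
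E=\Omega\big(n^{1+\theta/(m\rho)}\big)\qquad\text{and}\qquad U=\Omega\big(n^{1+\theta v/v'}\big)\,.
\end{equation}

For~\ref{lower:a}, take $F=K_4$ and $\delta=1/12$, so that $\theta=1/4$, and take $m$ large enough for~\eqref{eq:liminf}. Both bounds in~\eqref{eq:count} are then $\Omega(n^{1+1/(6m)})$. In these graphs a connected subgraph of radius $r$ contains $O(2^{r/m})$ vertices of degree three, so $O(2^{r/m})$ edges leave it. Thus they have expansion $O(2^{r/m})$, as claimed in the introduction.

For~\ref{lower:b}, take $m=1$. Now~\eqref{eq:liminf} holds for all $F$ and $\delta$, so~\eqref{eq:count} gives $E\ge n^{2-1/\rho-o(1)}$ and $U\ge n^{\rho-o(1)}$. The lifts of $K_{\Delta+1}$ have maximum degree $\Delta$ and $\rho=\Delta/2$. The lifts of $K_{D,p}$ are $D$-degenerate, and $\rho=Dp/(D+p)$ tends to $D$ as $p$ grows. This gives the three stated bounds. Since $\Delta$ is arbitrary, $u(\cH(n,s))=n^{2-o(1)}$.
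\end{proof}

Next we prove Theorem~\ref{thm:shallow}. We describe the host graph, isolate a condition under which a graph embeds in it, and then derive this condition from the absence of shallow clique minors. We use the following concentration inequality.

\begin{theorem}[Hoeffding~\cite{Hoe}]\label{thm:hoeffding}
Let $Y$ be a sum of independent random variables that take values in intervals of lengths $a_1,a_2,\dots$. Then $\Pr(|Y-\E Y|>z)\le2\exp\big(-2z^2/\sum_ia_i^2\big)$ for all $z>0$.
\end{theorem}

Our starting point is the block model of Allen, B\"ottcher and Liebenau~\cite{ABL}. Their idea is to give each scale of degrees its own block of host vertices. Vertices of large degree are rare, so their blocks are small and can be joined densely to the rest at little cost. We make two changes. First, we sort vertices by a \emph{weight} in place of their degree. A vertex is heavy if it has large degree, or if it helps to separate a heavy part of the graph. Second, random edges are of no use at density $n^{-1+\eps}$, as they form too few short cycles. We therefore divide each block into cells indexed by binary words, and join cells whose words nearly agree. The randomness moves into the embedding.

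From now on $D\ge1$ and $0<\gamma\le1/10$ are fixed and $n$ is large. We write $|y|$ for the length of a word $y$, and identify $\{0,1\}^L$ with $\mathbb F_2^L$.

\begin{definition}[block model]\label{def:model}
Let
\[L=\lceil(1-\gamma)\log n\rceil,\qquad K=n/2^L,\qquad \eta=\gamma/\log(2/\gamma),\qquad d=100L,\]
so that $n^\gamma/2\le K\le n^\gamma$. Two binary words $y,z$ of length at most $L$ are \emph{close} if they differ in at most $\eta\log n$ of the first $\min\{|y|,|z|\}$ positions. Fix a multiset $S$ of $d$ elements of $\{0,1\}^L$ such that
\begin{equation}\label{eq:bias}
\Big|\sum_{z\in S}(-1)^{\langle a,z\rangle}\Big|\le d/5\qquad\text{for all }a\ne0\,.
\end{equation}

Partition a set $W$ of $n$ vertices into \emph{bins} $Q_z$, for $z\in\{0,1\}^L$, each of size $\lfloor K\rfloor$ or $\lceil K\rceil$. For each of the $2^L-1$ words $y$ of length less than $L$, choose a different bin, and let the \emph{cell} $W_y$ consist of $\lfloor K/2\rfloor$ of its vertices. For $|y|=L$, let $W_y=\bigcup_{z\in y+S}Q_z$. The $j$th \emph{block} is the union of the cells $W_y$ with $|y|=j$.

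The graph $\Gamma(n,\gamma)$ has vertex set $W$. Two distinct vertices are adjacent if they lie in cells $W_y$ and $W_z$, possibly equal, such that $y$ and $z$ are close.
\end{definition}

A suitable $S$ exists: by Theorem~\ref{thm:hoeffding}, a random choice violates~\eqref{eq:bias} with probability at most $2^L\cdot2e^{-2L}<1$.

\begin{lemma}[properties of the block model]\label{lem:model}
The following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{model:a} For $j\le|y|$, a word $y$ is close to at most $n^{2\gamma}$ words of length $j$.
\item\label{model:b} The graph $\Gamma(n,\gamma)$ has at most $n^{1+4\gamma}$ edges.
\item\label{model:c} If $A,B\se\{0,1\}^L$ and $B\cap(A+S)=\emptyset$, then $25|A||B|\le(2^L-|A|)(2^L-|B|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{model:a}, we have
\[\sum_{i\le\eta\log n}\binom Li\le(2/\gamma)^{\eta\log n}(1+\gamma/2)^L\le n^{2\gamma}.\]
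Every cell has at most $2dK$ vertices, so the number of edges is at most
\[2^{L+1}(L+1)n^{2\gamma}(2dK)^2=8(L+1)d^2Kn^{1+2\gamma}\le n^{1+4\gamma},\]
which is~\ref{model:b}. For~\ref{model:c}, put $P=2^L$. By~\eqref{eq:bias}, the nontrivial eigenvalues of the Cayley multigraph generated by $S$ have absolute value at most $d/5$. Splitting the indicator vectors of $A$ and $B$ into their constant and mean-zero parts gives
\[0=e(A,B)\ge\frac{d|A||B|}{P}-\frac d{5P}\sqrt{|A|(P-|A|)|B|(P-|B|)}\,,\]
and~\ref{model:c} follows by rearranging.
\end{proof}

Our embedding strategy is to give each vertex of $H$ a word, and to embed it into the cell of that word. The next definition lists what we need from these words. Its last condition is used only for induced embeddings.

\begin{definition}[good addressing]\label{def:good}
Let $H$ have $n$ vertices. A \emph{good addressing} assigns to each vertex $v$ a binary word $x(v)$ of length at most $L$, its \emph{address}, so that the following hold.
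\begin{enumerate}[label=\rm(A\arabic*)]
\item\label{A1} Adjacent vertices have close addresses.
\item\label{A2} Each word of length less than $L$ is the address of at most $3K/8$ vertices. Each word of length $L$ is the address of at least $K/2$ and at most $2K$ vertices.
\item\label{A3} If $H$ is $D$-degenerate, then it has an orientation with out-degrees at most $D$ in which every arc $u\to v$ satisfies $2^{|x(v)|-|x(u)|}\le4n^{\gamma/2}$.
\end{enumerate}
\end{definition}

As in~\cite{EJM}, we use a matching in an expander to save vertices. The lower bound in~\ref{A2} lets us use every vertex of the host.

\begin{lemma}\label{lem:embed}
Every $n$-vertex graph with a good addressing is a subgraph of $\Gamma(n,\gamma)$.
\end{lemma}

\begin{proof}
By~\ref{A1}, it suffices to find an injection that sends each vertex $v$ into $W_{x(v)}$. First place the vertices whose addresses are shorter than $L$, which is possible by~\ref{A2}. Each bin now has between $K/3$ and $2K$ free vertices, and the total number of free vertices equals the number of vertices still to be placed.

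If the remaining vertices cannot be placed, then Hall's theorem gives a set $A\se\{0,1\}^L$ such that the vertices with addresses in $A$ outnumber the free vertices in the bins indexed by $A+S$. Let $B=\{0,1\}^L\sm(A+S)$. Taking complements, the free vertices in the bins indexed by $B$ outnumber the vertices with addresses in $\{0,1\}^L\sm A$. By~\ref{A2},
\[2K|A|>\tfrac K3(2^L-|B|)\qquad\text{and}\qquad2K|B|>\tfrac K2(2^L-|A|)\,.\]
Multiplying gives $24|A||B|>(2^L-|A|)(2^L-|B|)$, contrary to Lemma~\ref{lem:model}\ref{model:c}.
\end{proof}

Each bit of the addresses will come from a subgraph of $H$ of small treewidth, and the next lemma provides these subgraphs. Dvo\v{r}\'ak~\cite{Dvo} proved a statement of this kind by iterating a weighted form of the separator algorithm of Plotkin, Rao and Smith~\cite{PRS}. That takes about $\log n$ rounds and requires excluding minors of depth about $\log^2n$, which is too much to reach the threshold. We modify the algorithm so that a single round shrinks the pieces by a factor $n^{1/t}$. To do so we replace its branch sets by forests with up to $n^{1/t}$ components, and recover a clique by dependent random choice, as in~\cite{AKS}.

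\begin{lemma}\label{lem:delete}
Let $t\ge1$ and $h,n\ge2$ be integers, let $0<q\le1$, and put $p=\lceil n^{1/t}\rceil$ and $r=\lceil2t\log n/q\rceil$. Let $H$ be an $n$-vertex graph that does not have $K_h$ as a depth-$7r$ minor. Let $\mu\colon V(H)\to[1,\infty)$ have total $\mu(V(H))\le n^2$. Then there is $X\se V(H)$ with
\[\mu(X)\le q\,\mu(V(H))\qquad\text{and}\qquad\tw(H-X)\le192\,t\,r\,p^6h^8.\]
\end{lemma}

\begin{proof}
Put $J=8p^3h^4$ and $\sigma=3rJ^2=192rp^6h^8$. A \emph{bundle} is a union of at most $p$ vertex-disjoint trees in $H$, each of radius at most $2r$.

We first show that $H$ does not contain $J$ disjoint bundles with an edge between every two of them. Suppose that it does. Contract their trees, and add isolated vertices to obtain a graph on exactly $N=Jp$ vertices. It has at least $\binom J2$ edges, and so average degree at least $J/(2p)$. Let $Z$ be the common neighbourhood of two independent uniformly random vertices. By convexity,
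\[\E|Z|\ge\frac{(J/2p)^2}{N}=2h^4.\]
The expected number of pairs in $Z$ with fewer than $h^2$ common neighbours is at most $\binom N2(h^2/N)^2\le h^4/2$. Deleting a vertex from each such pair, for a suitable outcome, leaves at least $h$ vertices of which any two have at least $h^2$ common neighbours. Take $h$ of them. For each pair, greedily choose a different common neighbour outside these $h$ vertices, and merge it with one member of the pair. In $H$, this gives a $K_h$ minor whose branch sets have radius at most $2r+1+4r\le7r$, a contradiction.

We now prove by induction on $i$ that every $U\se V(H)$ with $|U|\le p^i$ has a subset $X$ with
\begin{equation}\label{eq:ind}
\mu(X)\le\frac{iq}t\,\mu(U)\qquad\text{and}\qquad\tw(H[U\sm X])\le i\sigma\,.
\end{equation}
The case $i=0$ is trivial, and the case $i=t$ is the lemma.

For $i\ge1$ we run the following process. It maintains a set $R$ of unprocessed vertices and a collection of \emph{active} bundles, which are disjoint from each other and from $R$. Initially $R=U$, $X=\emptyset$, and there are no bundles. For $A\se R$, let $\partial A$ be the set of vertices of $R\sm A$ with a neighbour in $A$. While $R\ne\emptyset$, we perform a step. We first deactivate every bundle that has no neighbour in $R$, and then do one of the following.
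\begin{enumerate}[label=\rm(\roman*)]
\item Suppose that some nonempty $A\se R$ has $|A|\le p^{i-1}$ and $\mu(\partial A)\le(q/t)\mu(A)$. Then we call $A$ a \emph{piece}, add $\partial A$ to $X$, and remove $A\cup\partial A$ from $R$.
\item Suppose that there is no such set. Then every ball of radius $r$ in $H[R]$ has more than $p^{i-1}$ vertices. Indeed, otherwise each of the $r$ increases of the radius multiplies its $\mu$-value by more than $1+q/t$, whereas $(1+q/t)^r\ge2^{qr/t}\ge n^2$.

Choose a maximal set of \emph{roots} at pairwise distance more than $2r$ in $H[R]$. Their balls of radius $r$ are disjoint, so there are at most $p$ roots. By maximality, $H[R]$ has a spanning forest with these roots and of depth at most $2r$. For each active bundle, choose a neighbour in $R$ and take its path to a root in this forest. The roots and these paths form a new bundle. We make it active and remove its vertices from $R$.
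\end{enumerate}
Each step shrinks $R$, so the process ends with $U$ partitioned into $X$, the pieces and the bundles. Any two bundles that are active together are joined by an edge, so fewer than $J$ are active at any time. Hence each bundle has at most $p+2rJ\le3rJ$ vertices. Define the \emph{bag} of a step to be the union of the bundles that are active at its end. It has at most $\sigma$ vertices.

A bundle stays active for as long as it has a neighbour in $R$. So if two bundles are adjacent, the earlier one is active when the later one is created. The bags therefore form a path decomposition of the subgraph induced by all the bundles. Once a piece $A$ has been removed, it has no neighbour in $R$. Thus distinct pieces are not adjacent, and all neighbours of $A$ in $U\sm(A\cup X)$ lie in the bag of the step that created $A$.

The pieces are disjoint, so at this point $\mu(X)\le(q/t)\mu(U)$. Apply the induction hypothesis to each piece $A$, and add the resulting set $X_A$ to $X$. This gives the first bound in~\eqref{eq:ind}. Take a tree decomposition of $H[A\sm X_A]$ of width at most $(i-1)\sigma$, add the bag of the step that created $A$ to all its bags, and attach it to the path decomposition at that step. Doing this for all pieces gives the second bound.
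\end{proof}

We can now construct the addresses. For each position $i$ we take a spanning subgraph $H_i$ of small treewidth, in such a way that every edge lies in almost all of the $H_i$. We then define a single weight function for which, in every $H_i$ and at every scale, the light vertices induce light components. The weight of a vertex determines its block. Its $i$th bit is a random bit that it shares with its component among the light vertices of $H_i$.

\begin{lemma}\label{lem:address}
There are $C,\delta>0$, depending only on $\gamma$, such that for large $n$ every $n$-vertex graph $H$ that does not have $K_{\lceil n^\delta\rceil}$ as a depth-$(C\log n)$ minor has a good addressing.
\end{lemma}

\begin{proof}
Let $V=V(H)$, and put
\[M=2^{4/\eta},\qquad t=\lceil24/\gamma\rceil,\qquad\delta=\gamma/64,\qquad C=15tM.\]
We use Lemma~\ref{lem:delete} with $q=1/M$ and $h=\lceil n^\delta\rceil$. For large $n$ we have $7r\le C\log n$, so the lemma applies, and it bounds the treewidth by $n^{3\gamma/8+o(1)}$.

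\smallskip\noindent\emph{The subgraphs.}
We choose $X_1,\dots,X_L$ in turn by multiplicative reweighting. Let
\[\mu_i(v)=M^{|\{j\le i\,:\,v\in X_j\}|},\]
and let $X_i$ be the set given by Lemma~\ref{lem:delete} for $\mu_{i-1}$. Then
\[\mu_i(V)\le\mu_{i-1}(V)+M\mu_{i-1}(X_i)\le2\mu_{i-1}(V).\]
So $\mu_i(V)\le2^in\le n^2$ throughout, as the lemma requires. In particular, each vertex lies in at most $2\log n/\log M=\frac12\eta\log n$ of the sets $X_i$. Let $H_i$ be obtained from $H$ by deleting all edges that meet $X_i$. Then $\tw(H_i)\le n^{3\gamma/8+o(1)}$, and
\begin{equation}\label{eq:missing}
\text{each edge of $H$ is missing from at most $\eta\log n$ of the graphs $H_i$.}
\end{equation}

A graph of treewidth less than $\tau$ can be split into components of at most half its order by deleting at most $\tau$ vertices. Applying this recursively to $H_i$ gives a rooted forest $F_i$ on $V$ in which each vertex has at most $(\tw(H_i)+1)(1+\log n)$ ancestors, and each edge of $H_i$ joins a vertex to one of its ancestors. Consequently, every connected subgraph of $H_i$ has a vertex that is an $F_i$-ancestor of all its other vertices.

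\smallskip\noindent\emph{The weights.}
Define a digraph on $V$ with an arc $u\to v$ whenever $v$ is a proper ancestor of $u$ in some $F_i$. If $H$ is $D$-degenerate, fix an orientation of $H$ with out-degrees at most $D$, and add its arcs as well. For large $n$, all out-degrees in this digraph are at most $T=n^{\gamma/2}$. Let $w(v)$ be the sum of $(2T)^{-\ell}$ over all directed walks that end at $v$, where $\ell\ge0$ is the length of the walk. There are at most $nT^\ell$ walks of length $\ell$, so
\begin{equation}\label{eq:weight}
w(V)\le2n\qquad\text{and}\qquad w(v)=1+\frac1{2T}\sum_{u\to v}w(u)\,.
\end{equation}
Let the \emph{level} $\lambda(v)$ be the largest $j\in[L]$ with $w(v)\le32\cdot2^{L-j}$, or $0$ if there is none. Let $V_j$ be the set of vertices of level $j$. For $j<L$, the vertices of $V_j$ have weight more than $16\cdot2^{L-j}$. Since $n=K2^L$, it follows from~\eqref{eq:weight} that
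\begin{equation}\label{eq:levels}
|V_j|\le\tfrac18K2^j\quad\text{for }j<L,\qquad\text{and}\qquad\tfrac78K2^L\le|V_L|\le K2^L.
\end{equation}

For $i\in[L]$, an \emph{$i$-part} is a component of $H_i[V_i\cup\dots\cup V_L]$. Each $i$-part $P$ has a vertex $v$ that receives an arc from all its other vertices. By~\eqref{eq:weight},
\[w(P)\le(2T+1)w(v)\le96T\,2^{L-i}.\]
Every vertex of $V_j$ has weight at least $2^{L-j}$, including when $j=L$. Hence
\begin{equation}\label{eq:parts}
|P\cap V_j|\le96T\,2^{j-i}\qquad\text{for every $i$-part $P$ and every $j\ge i$.}
\end{equation}

\smallskip\noindent\emph{The addresses.}
We shall choose one bit for each $i$-part, for every $i\in[L]$. The address $x(v)$ then has length $\lambda(v)$, and its $i$th bit is the bit of the $i$-part containing $v$.

Conditions~\ref{A1} and~\ref{A3} hold for every choice of the bits. If $uv\in E(H_i)$ and $i\le\min\{\lambda(u),\lambda(v)\}$, then $u$ and $v$ lie in the same $i$-part, so~\ref{A1} follows from~\eqref{eq:missing}. For~\ref{A3}, it is enough to consider an arc $u\to v$ with $\lambda(v)>\lambda(u)$. By~\eqref{eq:weight},
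\[16\cdot2^{L-\lambda(u)}<w(u)\le2Tw(v)\le64T\,2^{L-\lambda(v)},\]
and so $2^{\lambda(v)-\lambda(u)}\le4T$.

It remains to arrange~\ref{A2}. For a word $y$ with $|y|\le j$, let $V_j(y)$ be the set of vertices of $V_j$ whose address starts with $y$. We choose the bits for $i=1,\dots,L$ in turn so that
\begin{equation}\label{eq:balance}
\Big||V_j(y)|-2^{-i}|V_j|\Big|\le\frac i{4L}\,K2^{j-i}\qquad\text{for all $j\ge i$ and all $y\in\{0,1\}^i$.}
\end{equation}
This is trivial for $i=0$. Suppose that it holds for $i-1$, and give the $i$-parts independent uniform bits. Fix $j\ge i$ and $y\in\{0,1\}^{i-1}$, and put $a_P=|P\cap V_j(y)|$ for each $i$-part $P$. By~\eqref{eq:levels} and the induction hypothesis, $\sum_Pa_P=|V_j(y)|\le3K2^{j-i}$. Together with~\eqref{eq:parts}, this gives $\sum_Pa_P^2\le288TK4^{j-i}$. By Theorem~\ref{thm:hoeffding},
\[\Pr\Big(\Big||V_j(y0)|-\tfrac12|V_j(y)|\Big|>\frac{K2^{j-i}}{4L}\Big)\le2\exp\Big(-\frac K{2304\,TL^2}\Big)<n^{-2},\]
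where we used $K/T\ge n^{\gamma/2}/2$. There are at most $n^2$ pairs $(j,y)$, so some choice of bits avoids all these events. The set $V_j(y1)$ deviates from half of $V_j(y)$ by the same amount as $V_j(y0)$. Adding this deviation to half of the previous error gives~\eqref{eq:balance} for $i$.

Finally, take $i=j$ in~\eqref{eq:balance} and use~\eqref{eq:levels}. A word of length less than $L$ is the address of at most $K/8+K/4$ vertices. A word of length $L$ is the address of between $5K/8$ and $5K/4$ vertices. This proves~\ref{A2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shallow}]
We may assume that $\eps\le1$. Let $\gamma=\eps/(10D)$, and take $C$ and $\delta$ from Lemma~\ref{lem:address}. By Lemmas~\ref{lem:address} and~\ref{lem:embed}, the $n$-vertex graph $\Gamma(n,\gamma)$ is universal for $\cH$. By Lemma~\ref{lem:model}\ref{model:b}, it has at most $n^{1+\eps}$ edges.

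For the induced statement, a \emph{name} is a pair $(y,a)$, where $y$ is a word of length at most $L$ and $a\in[\lceil2K\rceil]$. There are at most $6n$ names. Call $(z,b)$ a \emph{candidate} for $(y,a)$ if $z$ is close to $y$ and $2^{|z|-|y|}\le4n^{\gamma/2}$. By Lemma~\ref{lem:model}\ref{model:a}, the number of candidates for a name is at most
\[(L+1)\cdot n^{2\gamma}\cdot4n^{\gamma/2}\cdot\lceil2K\rceil\le n^{4\gamma}-1.\]
A vertex of our host graph is a name together with a set of at most $D$ of its candidates. Two distinct vertices are adjacent if the name of one belongs to the set of the other. Each name occurs in at most $n^{4D\gamma}$ vertices. So the host has at most $6n^{1+4D\gamma}$ vertices and at most $6Dn^{1+8D\gamma}$ edges, and both numbers are at most $n^{1+\eps}$.

Let $H\in\cH$ be $D$-degenerate, and take a good addressing $x$. By~\ref{A2}, we can give the vertices $v$ distinct names of the form $(x(v),a)$. Map each vertex to its name together with the set of names of its out-neighbours in the orientation of~\ref{A3}. These are candidates by~\ref{A1} and~\ref{A3}. Two images are adjacent exactly when the two vertices are adjacent in $H$.
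\end{proof}

To deduce the main theorem, we check that a large shallow clique minor contains an expander whose edges are stretched by a factor of only $O(\log n)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eps>0$ and $D$, and take $C$ and $\delta$ from Theorem~\ref{thm:shallow}. Put $h=\lceil n^\delta\rceil$ and $r=C\log n$. Since $\eps$ is arbitrary, it suffices to show that for large $n$ no $H\in\cH(n,s)$ has $K_h$ as a depth-$r$ minor.

Cubic expanders have linear treewidth (see~\cite{GM}). So there is an absolute constant $a>0$ such that, for all large $h$, some $h$-vertex graph $F$ of maximum degree at most three has $\tw(F)\ge ah$. Let $c=a\delta/(25C)$. We use only that $s(k)\le ck/\log k$ for all large $k$.

Suppose that $K_h$, and hence $F$, is a depth-$r$ minor of $H$. To realise $F$, we need from each branch set only its centre and at most three paths of length at most $r$. Thus $H$ has a subgraph $G$ with $k$ vertices, where $h\le k\le4rh$, such that $\tw(G)\ge ah$.

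Now remove balanced separators from $G$ recursively, until all components have at most $\sqrt k$ vertices. A component with $m>\sqrt k$ vertices has a separator of size at most $2cm/\log k$. Along each branch of the recursion, $m$ shrinks by a factor of at least $3/2$ at every step. Hence
\[\tw(G)\le\frac{6ck}{\log k}+\sqrt k\le\frac{24cC}{\delta}\,h+o(h)<ah\,,\]
a contradiction.
\end{proof}

We finish with the application to counting, which needs only Lemma~\ref{lem:delete}.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume that the class is closed under subgraphs and has members of every order. Write $2^{a(n)n}$ for the number of its $n$-vertex members up to isomorphism. Let $H$ be one of them, with $n$ large, and put $\ell=\log\log n$.

Apply Lemma~\ref{lem:delete} with $\mu(v)=1+\deg(v)$, $t=100$ and $q=1/(\ell^2\log n)$. Here $\mu(V(H))=O(n)$ and $r=O(\ell^2\log^2n)$. Since $\beta<1/2$, we can take $h=n^{o(1)}$. Deleting the $O(n/(\ell^2\log n))$ edges that meet $X$ leaves a spanning subgraph $H'$ with $\tw(H')+1\le n^{0.1}$.

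Any subgraph of $H'$ with $m>n^{0.6}$ vertices is the union of two smaller subgraphs that have at least $m/3$ vertices each and share at most $n^{0.1}$ vertices. Splitting repeatedly, we write $H'$ as a union of $z$ subgraphs, each with between $n^{0.6}/3$ and $n^{0.6}$ vertices, whose orders sum to at most $n+zn^{0.1}$. Therefore $z\le4n^{0.4}$, and the sum is at most $n+4\sqrt n$. The graph $H$ is determined by the orders and isomorphism types of these subgraphs, at most $4\sqrt n$ identifications of pairs of vertices, and the deleted edges. Hence
\[a(n)\le(1+4n^{-1/2})\max\{a(m):n^{0.6}/3\le m\le n^{0.6}\}+O(\ell^{-2})\,.\]
In this range $\log\log m\le\ell-0.7$, so $1/\log\log m\ge1/\ell+0.7/\ell^2$. It follows by induction that $a(n)\le A(1-1/\log\log n)$ for all $n\ge16$, provided that $A$ is a sufficiently large constant.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{thm:lower} and~\ref{thm:main} determine the exponent of $u(\cH(n,s))$ on both sides of the order $k/\log k$, but not at that order itself. For $c>0$, let $s_c(k)=\max\{1,ck/\log(2k)\}$ and
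\[\alpha(c)=\limsup_{n\to\infty}\frac{\log u(\cH(n,s_c))}{\log n}\,.\]
The proof of Theorem~\ref{thm:main} shows that $\alpha(c)\to1$ as $c\to0$. By~\eqref{eq:liminf} and~\eqref{eq:count}, we have $\alpha(c)\to2$ as $c\to\infty$, and $\alpha(c)\ge1+\Omega(c)$ for $c\le1$. Our upper bound approaches $1$ much more slowly than this, mainly because of the reweighting in Lemma~\ref{lem:address}.

\begin{question}
Is $\alpha(c)=1+\Theta(c)$ as $c\to0$?
\end{question}

We have not tried to optimise the factors $n^{o(1)}$, and we claim no improvement on the explicit error terms known for planar graphs and minor-closed classes~\cite{DGJMMW1,EJM,Rot}. On the other hand, our host does not depend on the class. For fixed $\gamma$, the same graphs $\Gamma(n,\gamma)$ are universal for every class of subexponential expansion, and for $\cH(n,s)$ with every $s(k)=o(k/\log k)$, once $n$ is large enough in terms of the class.

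Finally, our induced-universal graphs require bounded degeneracy, since a vertex spends $o(\log n)$ bits on each of its out-neighbours. We do not know whether $s(k)=o(k/\log k)$ alone implies $\uind(\cH(n,s))=n^{1+o(1)}$.

\begin{thebibliography}{99}
\small

\bibitem{ABL} P.~Allen, J.~B\"ottcher and A.~Liebenau, Universality for graphs of bounded degeneracy, arXiv preprint, 2023.

\bibitem{AC} N.~Alon and M.~Capalbo, Optimal universal graphs with deterministic embedding, \emph{Proc.\ SODA}, 2008.

\bibitem{ACKRRS} N.~Alon, M.~Capalbo, Y.~Kohayakawa, V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, Universality and tolerance, \emph{Proc.\ FOCS}, 2000.

\bibitem{ADJMNS} N.~Alon, N.~Dodson, C.~Jackson, R.~McCarty, R.~Nenadov and L.~Southern, Universality for graphs with bounded density, preprint.

\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov, Tur\'an numbers of bipartite graphs and related Ramsey-type questions, \emph{Combin.\ Probab.\ Comput.}\ 12 (2003).

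\bibitem{AGS} G.~Arzhantseva, E.~Guentner and J.~\v{S}pakula, Coarse non-amenability and coarse embeddings, \emph{Geom.\ Funct.\ Anal.}\ 22 (2012).

\bibitem{BCEGS} L.~Babai, F.~R.~K.~Chung, P.~Erd\H{o}s, R.~L.~Graham and J.~H.~Spencer, On graphs which contain all sparse graphs, \emph{Ann.\ Discrete Math.}\ 12 (1982).

\bibitem{BCLR} S.~N.~Bhatt, F.~R.~K.~Chung, F.~T.~Leighton and A.~L.~Rosenberg, Universal graphs for bounded-degree trees and planar graphs, \emph{SIAM J.\ Discrete Math.}\ 2 (1989).

\bibitem{BDSZZ} \'E.~Bonnet, J.~Duron, J.~Sylvester, V.~Zamaraev and M.~Zhukovskii, Small but unwieldy: a lower bound on adjacency labels for small classes, arXiv:2307.11225.

\bibitem{Cap} M.~Capalbo, Small universal graphs for bounded-degree planar graphs, \emph{Combinatorica} 22 (2002).

\bibitem{Chung} F.~R.~K.~Chung, Separator theorems and their applications, in \emph{Paths, Flows, and VLSI-Layout}, Springer, 1990.

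\bibitem{CG} F.~R.~K.~Chung and R.~L.~Graham, On universal graphs for spanning trees, \emph{J.\ London Math.\ Soc.}\ 27 (1983).

\bibitem{DEGJMM} V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek and P.~Morin, Adjacency labelling for planar graphs (and beyond), \emph{J.\ ACM} 68 (2021).

\bibitem{DGJMMW1} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin and D.~R.~Wood, Adjacency labelling for proper minor-closed graph classes, arXiv:2605.06616.

\bibitem{DGJMMW2} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin and D.~R.~Wood, You can have it all: small sparse induced-universal graphs for minor-closed classes, arXiv:2611.14194.

\bibitem{Dvo} Z.~Dvo\v{r}\'ak, On classes of graphs with strongly sublinear separators, arXiv:1710.03117.

\bibitem{DN} Z.~Dvo\v{r}\'ak and S.~Norine, Small graph classes and bounded expansion, \emph{J.\ Combin.\ Theory Ser.~B} 100 (2010).

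\bibitem{ES} P.~Erd\H{o}s and H.~Sachs, Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl, \emph{Wiss.\ Z.\ Martin-Luther-Univ.\ Halle-Wittenberg Math.-Natur.\ Reihe} 12 (1963).

\bibitem{EJM} L.~Esperet, G.~Joret and P.~Morin, Sparse universal graphs for planarity, arXiv:2010.05779.

\bibitem{GM} M.~Grohe and D.~Marx, On tree width, bramble size, and expansion, \emph{J.\ Combin.\ Theory Ser.~B} 99 (2009).

\bibitem{Hoe} W.~Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J.\ Amer.\ Statist.\ Assoc.}\ 58 (1963).

\bibitem{MS} G.~Moshkovitz and A.~Shapira, Decomposing a graph into expanding subgraphs, \emph{Random Structures Algorithms} 52 (2018).

\bibitem{NO} J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez, \emph{Sparsity: Graphs, Structures, and Algorithms}, Springer, 2012.

\bibitem{Osa} D.~Osajda, Small cancellation labellings of some infinite graphs and applications, \emph{Acta Math.}\ 225 (2020).

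\bibitem{PRS} S.~Plotkin, S.~Rao and W.~D.~Smith, Shallow excluded minors and improved graph decompositions, \emph{Proc.\ SODA}, 1994.

\bibitem{Rot} N.~Rotbart, Tight B-trees for adjacency labeling, arXiv:2611.11444.

\end{thebibliography}

\end{document}
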